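# On Classical Homotopy Theory in Homotopy Type Theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Higher inductive types make spheres and other cell complexes available in type theory, but classical theorems about them have had to be proved again one at a time. This paper shows that univalent type theory with pushouts proves that its homotopy category of finite complexes is the classical one. The main step is a geometric realization of arbitrary simplicial sets, defined inside type theory, which preserves fibre sequences and mapping spaces out of finite complexes. Every first-order statement about this homotopy category is then provably equivalent to the arithmetical statement that expresses it classically. With propositional resizing, every such ∀∃ statement that is provable in ZFC is a theorem of homotopy type theory. Examples are the Hopf invariant one theorem and Nishida's nilpotence theorem.

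## 1 Introduction

Higher inductive types and univalence allow a synthetic development of homotopy theory [29], in which the sphere $S^n$ is an inductively defined type. Coquand, Huber and Mörtberg [11] gave these types a constructive semantics, so the development is consistent and has computational content. How much of classical homotopy theory it can reach is a separate question. The known results, such as Brunerie's theorem $\pi_4(S^3)\cong\mathbb Z/2$ [5, 19], each required a new proof.

There is a natural plan for importing classical results all at once. Simplicial sets and their homotopy groups are set-level notions that type theory can express, so it remains to compare them with types. For this one needs the geometric realization of a simplicial set. It can be written down up to any dimension fixed in the metatheory (cf. [17]). However, the definition grows with the dimension, because attaching $n$-simplices requires coherence data of level $n$. This obstacle is discussed in [6]. To our knowledge, no internal comparison of the synthetic and classical groups $\pi_k(S^n)$ was known for variable $k$ and $n$.

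**Contributions.** We first construct a realization $|X|$ of any simplicial set $X$. For a Kan complex $X$ and a finite simplicial set $K$ we prove
$$|X^K|\simeq(|K|\to|X|),\qquad \pi_n|X|\cong\pi_nX .$$
The construction rests on the Kan–Thurston theorem [15]. Each simplex is replaced by an acyclic groupoid. Gluing groupoids needs no higher coherence, and one final pushout removes the unwanted part of the fundamental group. The resulting comparison:

1. is uniform, since dimensions are variables of the type theory;
2. uses no choice, excluded middle, Whitehead principle or decidable equality; and
3. stays in the universe of $X$.

We then prove a transfer theorem. Each first-order sentence about the homotopy category of finite complexes is provably equivalent to its classical form, which is a sentence of arithmetic (Theorem 17). In this language, synthetic homotopy theory is therefore limited only by the arithmetical strength of the type theory. With propositional resizing it proves every ∀∃ theorem of ZFC, and with excluded middle every theorem of ZFC (Corollary 18).

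**Outline.** Section 2 states the existence of the realization, derives the comparison from it (Sections 2.1–2.3), and then gives the construction (Sections 2.4 and 2.5). Section 3 contains the transfer theorem and examples. Section 4 discusses open questions and related work. A logical lemma is proved in the appendix.

## 2 Geometric realization

By HoTT we mean Martin-Löf type theory with $\Pi$-, $\Sigma$- and identity types, natural numbers, and univalent universes closed under pushouts. The cubical type theory of [11] has this structure. Truncations, set quotients and sequential colimits are definable [23]. Everything in this section is proved in HoTT, and "set" means h-set. We use the following standard facts [24, 28].

- Pushouts commute with sums, with pushouts and with sequential colimits.
- (Descent.) If the squares in a map of spans or of sequences are pullbacks, so are the squares formed with the induced map of colimits.
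- Path types in a sequential colimit are the sequential colimits of the path types.

We will not need an internal notion of coherent functor into the universe. Each functor into types that we construct is a pushout of pseudofunctors with values in 1-types, and for 1-types a pseudofunctor carries all the coherence there is. In any given context we therefore have a functor into the ∞-category of types in that context, which is locally cartesian closed [16]. In particular, a commutative square, cube or other diagram of fixed finite shape is sent to a homotopy coherent one. Only finitely many shapes occur below. Internal natural numbers are parameters of the objects in a diagram, never of its shape.

Presheaves are set-valued. An *inclusion* of presheaves is a map that is levelwise of the form $A\to A+A'$. We write $\Delta^n_+$ for the representable semisimplicial set, $\Delta^n$ for the representable simplicial set, and $UX$ for the semisimplicial set underlying a simplicial set $X$.

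**Definition 1.** A functor from a category of presheaves to types is *exact* if it preserves sums indexed by sets, pushouts along inclusions, and unions of sequences of inclusions. It is a *realization* if it is exact and sends representables to contractible types.

We prove the following in Section 2.5.

**Theorem 2.** *There is a realization $X\mapsto|X|$ of semisimplicial sets.*

### 2.1 Horns and homotopies

An *anodyne extension* is a finite or countable composite of pushouts of sums of horn inclusions.

**Lemma 3.** *A realization of semisimplicial or simplicial sets sends anodyne extensions to equivalences, and the boundary of the $n$-simplex to $S^{n-1}$, where $S^{-1}$ is empty.*

*Proof.* We show by induction on $n$ and $r$ that a union of $r$ facets of the $n$-simplex, with $1\le r\le n$, has contractible realization. For $r=1$ it is a simplex. For $r>1$, the last facet meets the union of the others in $r-1$ of its own facets, so we have a pushout of contractible types.

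The case $r=n$ shows that horn inclusions become equivalences, and exactness extends this to anodyne extensions. The boundary is the pushout of a horn and a facet along the boundary of that facet, which gives the last claim by induction. ∎

Filtering by skeleta, we see that $|X|$ is built by attaching one $n$-cell for each element of $X_n$. Hence $X_0\to|X|$ is surjective, and $\lVert\,|X|\,\rVert_0$ is the quotient $\pi_0X$ of $X_0$ by the edges.

**Lemma 4.** *The functor $X\mapsto|UX|$ is a realization of simplicial sets.*

*Proof.* The functor $U$ preserves colimits and inclusions. The cone on a semisimplicial set $Y$ has an extra vertex $v$ and a simplex $v*y$ for each simplex $y$. It is an anodyne extension of $v$: attach the simplices $v*y$ along their 0-th horns, in order of dimension. So its realization is contractible. Now $U\Delta^n$ is a retract of its cone, by sending $v$ to $0$ and $v*(a_0,\dots,a_m)$ to $(0,a_0,\dots,a_m)$. ∎

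We write $|X|$ for $|UX|$.

The cylinder $Y\otimes\Delta^1$ on a semisimplicial set has as $k$-simplices the triples $(y,\alpha,\beta)$, where $y\in Y_m$, the map $(\alpha,\beta):[k]\to[m]\times[1]$ is injective and monotone, and $\alpha$ is surjective. For an inclusion $A\subseteq Y$ and $\varepsilon\in\{0,1\}$, the inclusion
$$A\otimes\Delta^1\ \cup\ Y\otimes\{\varepsilon\}\ \subseteq\ Y\otimes\Delta^1 \tag{1}$$
is anodyne: the prism on each $m$-simplex outside $A$ is filled by $m+1$ horn fillings. For a simplicial set $X$ there is a map $UX\otimes\Delta^1\to U(X\times\Delta^1)$ sending $(x,\alpha,\beta)$ to $(x\alpha,\beta)$. It gives a common retraction $r:UX\otimes\Delta^1\to UX$ of the two ends.

A *Kan fibration* is a map of simplicial sets with chosen fillers for horns. A *trivial fibration* has chosen fillers for boundaries.

**Lemma 5.** *The two ends of a map $UX\otimes\Delta^1\to Z$ have homotopic realizations. In particular, so do simplicially homotopic maps. The realization of a trivial fibration is an equivalence.*

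*Proof.* By (1) and Lemma 3, both end inclusions realize to equivalences. Both are inverse to $|r|$, so they are homotopic.

If $p:X\to Y$ is a trivial fibration, then $Up$ lifts against all inclusions of semisimplicial sets, by induction on dimension. So $Up$ has a section $s$. Lifting $Up\circ r$ with ends $\mathrm{id}$ and $s\circ Up$ shows that $|s|$ is inverse to $|p|$. ∎

### 2.2 Kan fibrations

**Lemma 6.** *If $p:E\to\Delta^n$ is a Kan fibration and $k$ is a vertex, then the inclusion of the fibre $E_k\to E$ realizes to an equivalence.*

*Proof.* Let $E'\subseteq E$ be the part over the face spanned by $0,\dots,k$. The inequality $\min(-,k)\le\mathrm{id}$ is a homotopy on $\Delta^n$ that is constant on this face. Using (1), lift it to a map $UE\otimes\Delta^1\to UE$ that is the identity at the end $1$ and is $r$ on $UE'\otimes\Delta^1$. The end $0$ is a retraction onto $UE'$, so $|E'|\to|E|$ is an equivalence by Lemma 5. The same argument with $\mathrm{id}\le\max(-,k)$ applies to $E_k\subseteq E'$. ∎

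**Theorem 7.** *Realization preserves the pullback of a Kan fibration along any map of simplicial sets.*

*Proof.* Call a Kan fibration $p:E\to B$ *good* if $|E_b|$ is the homotopy fibre of $|p|$ at $b$, by the canonical map, for every vertex $b$. Let $p'$ be the pullback of $p$ along $B'\to B$. We make two observations.

- If $p$ and $p'$ are good, the square realizes to a pullback. This can be checked on fibres, and the vertices cover $|B'|$.
- If $p'$ is good, the square realizes to a pullback, and every vertex of $B$ comes from $B'$, then $p$ is good.

It is thus enough to show that every Kan fibration is good. Over a sum of simplices this follows from Lemma 6.

Next let $B$ be a cell complex. This means a union of stages $B_n$, where $B_{-1}$ is empty and $B_n$ is the pushout of $I_n\times\partial\Delta^n\to I_n\times\Delta^n$ along a map to $B_{n-1}$, for some set $I_n$. We show by induction on $n$ that Kan fibrations over complexes with no cells above dimension $n$ are good. The case $n=0$ has been covered.

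For the step, pull $E$ back to the pushout square defining $B_n$. This gives a cube whose top and bottom are pushouts along inclusions. The fibrations over $B_{n-1}$, $I_n\times\partial\Delta^n$ and $I_n\times\Delta^n$ are good, so the two back faces realize to pullbacks. By descent so do the front faces, and the fibration over $B_n$ is good. Descent for sequences extends this to $B$.

Finally let $B$ be arbitrary. Build a cell complex $B'$ over $B$ by attaching one $n$-cell for each simplex $\Delta^n\to B$ with a lift of its boundary to $B'_{n-1}$. Then $B'\to B$ is a trivial fibration, and so is its pullback to $E$. Both realize to equivalences by Lemma 5, and the second observation applies. ∎

### 2.3 Mapping spaces

A simplicial set is *finite* if it is obtained from the empty one by attaching finitely many simplices along their boundaries. Induction on a finite simplicial set will mean induction on its dimension and then on its number of cells.

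**Lemma 8.** *For finite $K$ and any $Y$, the map $|K\times Y|\to|K|\times|Y|$ is an equivalence.*

*Proof.* Both sides are exact in $K$. For $K=\Delta^n$, the projection $\Delta^n\times Y\to Y$ is a simplicial homotopy equivalence. Conclude by induction on $K$. ∎

Evaluation $K\times X^K\to X$ therefore induces a map $c_K:|X^K|\to(|K|\to|X|)$, natural in $K$. If $X$ is a Kan complex and $L\subseteq K$ are finite, then $X^K\to X^L$ is a Kan fibration. The usual proof [13] constructs the fillers explicitly, so it is valid here (see [14]). For pointed $K$ and $X$, we write $X^K_*$ for the fibre of $X^K\to X$ over the base point.

**Theorem 9.** *For finite $K$ and a Kan complex $X$, the map $c_K$ is an equivalence. In the pointed case it induces $|X^K_*|\simeq(|K|\to_*|X|)$.*

*Proof.* For empty $K$ both sides are contractible, and for $K=\Delta^0$ the map is the identity. The case $K=\Delta^n$ follows by naturality, since $X\to X^{\Delta^n}$ is a simplicial homotopy equivalence.

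Let $K=K'\sqcup_{\partial\Delta^n}\Delta^n$. Then $X^K$ is the pullback of the Kan fibration $X^{\Delta^n}\to X^{\partial\Delta^n}$ along $X^{K'}\to X^{\partial\Delta^n}$. By Theorem 7, the source of $c_K$ is the pullback of the sources of $c_{K'}$, $c_{\partial\Delta^n}$ and $c_{\Delta^n}$. By exactness, its target is the pullback of their targets. The claim follows by induction on $K$. For the pointed statement, take fibres and use Theorem 7 again. ∎

Put $\Sigma K=K\wedge(\Delta^1/\partial\Delta^1)$. Lemma 8 and exactness give a natural equivalence $|\Sigma K|\simeq|K|\wedge S^1$, and we write the latter type as $\Sigma|K|$.

**Corollary 10.** *For finite $K$ and a Kan complex $X$, the map $f\mapsto|f|$ is a bijection from simplicial homotopy classes to $\lVert\,|K|\to|X|\,\rVert_0$. The same holds for pointed maps. For pointed maps out of $\Sigma K$ it is a group isomorphism. In particular $\pi_nX\cong\pi_n|X|$ for all $n\ge1$.*

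*Proof.* The bijections are the 0-truncations of the equivalences in Theorem 9. For a pointed Kan complex $Y$, the bijection $\pi_1Y\to\pi_1|Y|$ sends an edge to the loop along it. It is a homomorphism, because composites are witnessed by 2-simplices and $|\Delta^2|$ is contractible. Apply this to $Y=X^K_*$ and curry. ∎

For any simplicial set $X$, let $\widehat X$ be obtained by attaching a filler for every horn, and repeating this $\omega$ times. It is a Kan complex and an anodyne extension of $X$. Hence $|X|\simeq|\widehat X|$, and Corollary 10 describes the maps from $|K|$ into any realization.

### 2.4 Acyclic groupoids

We now prepare the proof of Theorem 2. Groupoids here are strict: they have a set of objects. They form an ordinary category, with colimits given by generators and relations. A groupoid $G$ has a classifying 1-type $BG$ [29, §9.9], whose paths are the arrows of $G$. Maps from $BG$ to a 1-type $Z$ correspond to functors $G\to Z$. A functor is faithful exactly when the induced map of classifying types is 0-truncated.

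A type is *acyclic* if its suspension is contractible. We use two results that have been proved in HoTT.

- **(W)** [30] The pushout of two 0-truncated maps between 1-types is a 1-type, and the two maps into it are 0-truncated.
- **(H)** [7] The presentation complex $H$ of Higman's group $F$, which has one point, four loops and four discs, is an acyclic 1-type. The generators of $F$ have infinite order.

Thus $H=BF$. Fix a generator $t$ of $F$.

**Lemma 11.** *Let $G\leftarrow A\to G'$ be faithful functors, one of which is bijective on objects, and let $P$ be their pushout. Then $BP$ is the pushout of $BG\leftarrow BA\to BG'$, and $G\to P$ and $G'\to P$ are faithful.*

*Proof.* Say $A\to G'$ is bijective on objects, and let $Z$ be a 1-type. A map from the pushout of types to $Z$ consists of a functor $G\to Z$ and an extension to $G'$ of its restriction to $A$. The extension is already determined on objects, so this is the same as a functor $P\to Z$. Thus $BP$ is the 1-truncation of the pushout of types. Now apply (W). ∎

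Let $\mathcal P$ be the poset of non-empty finite subsets of $\mathbb N$. A *shape* is a finite downward closed subset of $\mathcal P$, and its *vertices* are the numbers $x$ such that $\{x\}$ belongs to it. In this subsection $K$ and $L$ denote shapes. For $\sigma\in\mathcal P$, let $[\sigma]$ be the shape of all non-empty subsets of $\sigma$, and $\partial\sigma$ the shape of the proper ones.

**Definition 12.** The groupoid $C(K)$ has the vertices of $K$ as objects. It has the generators

- $e_{xy}:x\to y$ for all vertices $x,y$, and
- $f_{\rho,x}:x\to x$ for $f\in F$ and $x\in\rho\in K$ with $\#\rho\ge2$.

For $g:x\to y$ with $x,y\in\tau$ and $\#\tau\ge2$, put $g^\tau=t_{\tau,y}\,g\,t_{\tau,x}^{-1}$. The relations say that $e_{yz}e_{xy}=e_{xz}$, that each $f\mapsto f_{\rho,x}$ is a homomorphism, and that
$$f_{\rho,y}\,g^\tau=g^\tau f_{\rho,x} \tag{2}$$
whenever $\tau\subsetneq\rho$, $\#\tau\ge2$, and $g:x\to y$ is a generator of $C(\partial\tau)$.

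Put $T(\sigma)=C(\partial\sigma)$ if $\#\sigma\ge2$, and let $T(\{x\})$ be the trivial groupoid on $x$. For $\tau\subsetneq\sigma$, define $T(\tau)\to T(\sigma)$ as the inclusion on objects and as $g\mapsto g^\tau$ on arrows (there is nothing to define on arrows if $\#\tau=1$). Relation (2) gives $(g^\tau)^\rho=g^\tau$, so $T$ is a functor on $\mathcal P$.

Put $T(K)=\operatorname{colim}_{\sigma\in K}T(\sigma)$. Again by (2), the maps $g\mapsto g^\sigma$ define a functor
$$\kappa_K:T(K)\to C(K).$$
It is the identity on objects and natural in $K$.

Suppose $L=K\cup\{\sigma\}$, with $\sigma\notin K$ maximal and $\#\sigma\ge2$. Write $D=T(\partial\sigma)$ and $E=C(\partial\sigma)=T(\sigma)$. The map $D\to E$ is $\kappa_{\partial\sigma}$, and the presentations give
$$T(L)=T(K)\sqcup_DE,\qquad C(L)=C(K)\sqcup_D(D\times F). \tag{3}$$

**Lemma 13.** *For shapes $K\subseteq L$, the functors $T(K)\to T(L)$, $C(K)\to C(L)$ and $\kappa_L$ are faithful.*

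*Proof.* We use induction on the size of $L$. It suffices to treat $L=K\cup\{\sigma\}$ with $\sigma\notin K$ maximal.

If $\sigma$ is a vertex, then $T(L)$ is $T(K)$ with an isolated object added. Also $C(K)\to C(L)$ is an equivalence, unless $K$ is empty. The claims follow.

Otherwise, the four functors out of $D$ in (3) are faithful by the induction hypothesis. Lemma 11 gives the first two claims. For the third, we first show that
$$\varphi:E\sqcup_DE\to E\sqcup_D(D\times F)$$
is faithful, where $\varphi$ is the inclusion on the first copy of $E$ and is $g\mapsto g^\sigma$ on the second. It factors as
$$E\sqcup_DE\to E\sqcup_D(D\times\mathbb Z)\to E\sqcup_D(D\times F),$$
with $\mathbb Z$ generated by $t$. The second functor is faithful by Lemma 11, since $t$ has infinite order.

For the first functor, let $\mathbb Z$ act on $E\sqcup_DE$ with the generator exchanging the two copies. This action fixes $D$. So there is a functor
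$$E\sqcup_D(D\times\mathbb Z)\to(E\sqcup_DE)\rtimes\mathbb Z$$
that sends $E$ to the first copy. Its composite with the first functor is the inclusion of $E\sqcup_DE$ in the semidirect product, which is faithful. Hence $\varphi$ is faithful.

Now factor $\kappa_L$ as
$$T(K)\sqcup_DE\to C(K)\sqcup_DE\to C(L).$$
The first functor is the pushout of $\kappa_K$ along $T(K)\to T(L)$. The second is the pushout of $\varphi$ along $E\sqcup_DE\to C(K)\sqcup_DE$, which in turn is the pushout of $E\to C(K)$ along $E\to E\sqcup_DE$. Lemma 11 applies to each of these three pushouts, so $\kappa_L$ is faithful. ∎

It follows that $B$ sends both pushouts in (3) to pushouts of types.

Call a map $A\to A'$ a *$\Sigma$-equivalence* if $(A'\to P)\to(A\to P)$ is an equivalence for every identity type $P$. These maps satisfy 2-out-of-3, and are stable under pushout and under product with any type. A map from the suspension of $A$ to $Z$ is given by $z,z':Z$ and a map $A\to(z=z')$. So $A$ is acyclic exactly when $A\to1$ is a $\Sigma$-equivalence.

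Call a type *finite-dimensional* if every family of ∞-connected types over it merely has a section. The empty and unit types have this property. It is preserved by pushouts: choose sections over the two ends of the span, and then a section of the ∞-connected family of paths between them over the middle. It is preserved by $A\mapsto A\times H$, because $A\times H$ is built from $A$ by finitely many pushouts.

**Lemma 14.** *The types $BT(K)$ and $BC(K)$ are finite-dimensional. If $K$ is non-empty, then $BC(K)$ is acyclic.*

*Proof.* We use induction on the size of $K$. Adding a vertex was described in the proof of Lemma 13. For the other steps use (3), noting that $BD\to BD\times H$ is a $\Sigma$-equivalence. ∎

### 2.5 Existence of the realization

Let $X$ be a presheaf on $\mathcal P$. Shapes are examples, and $[\sigma]$ is the representable presheaf. Extend $T$ by
$$T(X)=\operatorname*{colim}_{\sigma\in\mathcal P,\ x\in X(\sigma)}T(\sigma).$$
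Let $M(X)$ be the set of tuples $(\sigma,x,\rho,v)$ with $x\in X(\sigma)$, $v\in\rho\subsetneq\sigma$ and $\#\rho\ge2$. Such a tuple marks the copy $f\mapsto f_{\rho,v}$ of $F$ in the groupoid $T(\sigma)$ indexed by $x$. This gives a functor $M(X)\times F\to T(X)$, natural in $X$. Define $R(X)$ as the pushout of types
$$M(X)\longleftarrow M(X)\times H\longrightarrow BT(X).$$
This is a span of 1-types obtained from a strictly functorial span of groupoids, as announced at the start of the section.

**Proposition 15.** *The functor $R$ is a realization of presheaves on $\mathcal P$.*

*Proof.* *Representables.* If $\#\sigma=1$, then $R[\sigma]$ is a point. Otherwise put $Y=R[\sigma]$. It is obtained from $BC(\partial\sigma)$ by coning off finitely many copies of $H$. By Lemma 14, it is acyclic and finite-dimensional.

The 1-truncation of $Y$ is presented by $C(\partial\sigma)$ with all marked arrows made identities. Every generator $f_{\rho,v}$ is marked, so only the $e_{xy}$ remain, and $Y$ is simply connected.

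If $Y$ is $n$-connected, the Freudenthal theorem [29, Theorem 8.6.4] makes $Y\to\Omega\Sigma Y\simeq1$ a $2n$-connected map. Hence $Y$ is ∞-connected. For a point $y_0$, the family $y\mapsto(y_0=y)$ is then ∞-connected, so it merely has a section. Thus $Y$ is contractible.

*Sums and unions.* The functors $T$ and $M$ preserve colimits. The functor $B$ preserves sums indexed by sets. It also preserves sequential colimits along functors that are injective on objects, by the description of paths in a sequential colimit. Pushouts commute with both kinds of colimit.

*Attaching cells.* Let $X'$ be the pushout of $\sum_i\partial\sigma_i\to\sum_i[\sigma_i]$ along a map to $X$, where all $\sigma_i$ have the same size. Size one is a case of sums, so assume the size is at least two.

The terminal presheaf $1$ is the union of the $[\{0,\dots,m\}]$, so $T(\partial\sigma_i)\to T(1)$ is faithful by Lemma 13. This functor factors through $T(X)$. Hence $\sum_iT(\partial\sigma_i)\to T(X)$ is faithful. By Lemmas 11 and 13, $BT$ preserves our pushout. So do $M$ and $M\times H$, since for $M$ it is a pushout of sets along a complemented inclusion. Therefore $R$ preserves it.

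*Pushouts along inclusions.* An inclusion $X\subseteq X'$ is a countable composite of cell attachments, one for each size. Its pushout along $X\to Y$ attaches the same cells to $Y$. By pasting of pushouts, $R$ preserves the square at each stage, and we pass to the union. ∎

*Proof of Theorem 2.* For a semisimplicial set $X$ and $\sigma=\{d_0<\dots<d_k\}$, let $(\operatorname{sd}X)(\sigma)$ be the set of chains of face inclusions $[d_0]\to\dots\to[d_k]$ together with an element of $X_{d_k}$. This is the barycentric subdivision, with each vertex labelled by a dimension. It is a presheaf on $\mathcal P$, and $\operatorname{sd}$ preserves colimits and inclusions. So
$$|X|:=R(\operatorname{sd}X)$$
is exact.

The proof of Lemma 3 applies to $R$, with a horn of $[\sigma]$ meaning the union of all facets but one. Now $\operatorname{sd}\Delta^n_+$ is the cone on $\operatorname{sd}\partial\Delta^n_+$, so it is obtained from its apex by filling horns. Hence $|\Delta^n_+|$ is contractible. ∎

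## 3 Classical homotopy theory in type theory

### 3.1 Background: finite complexes

A type is a *finite complex* if it can merely be obtained from the empty type by finitely many pushouts of maps $S^{n-1}\to1$. The attaching maps are arbitrary functions of the type theory.

Finite simplicial sets can be coded by natural numbers. For finite $K$, the simplices of $\widehat K$ are finite formal expressions, and its structure is primitive recursive in the code of $K$. Any finitely many of these simplices lie in a finite anodyne extension of $K$ inside $\widehat K$.

**Proposition 16.** *A type is a finite complex if and only if it is merely equivalent to $|K|$ for some finite simplicial set $K$.*

*Proof.* Each such $|K|$ is a finite complex by exactness and Lemma 3. Conversely, suppose a cell is attached to $|K|$ along $S^{n-1}\simeq|\partial\Delta^n|\to|K|$. By Corollary 10, the attaching map merely comes from some $u:\partial\Delta^n\to\widehat K$. This factors through a finite anodyne extension $K'$ of $K$. The new type is then equivalent to $|K'\sqcup_u\Delta^n|$. ∎

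### 3.2 A common language for finite complexes

Consider the first-order language with a sort of numbers, a sort of objects, and a sort $[X,Y]$ of arrows for any two objects. It has:

- the primitive recursive functions;
- the objects $S^0$, $X\times Y$ and $\Sigma X$;
- identities, zero arrows, composition, projections, pairing, suspension of arrows, and the sum on $[\Sigma X,Y]$.

Operations may be iterated a variable number of times, giving terms such as $S^n=\Sigma^nS^0$, $\Sigma^n\alpha$ and $m\alpha$. Atomic formulas are equations between numbers or between parallel arrows. A sentence $\phi$ has three readings.

**Classical reading.** Objects are pointed finite CW complexes, and arrows are pointed homotopy classes.

**Synthetic reading $\phi^{\mathrm{syn}}$.** Objects are pointed types that are finite complexes, and $[X,Y]$ is $\lVert X\to_*Y\rVert_0$. Disjunction and existence are truncated.

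**Arithmetical reading $\phi^{\mathrm{ar}}$.** Objects are codes of finite pointed simplicial sets. Arrows are codes of pointed maps $K\to\widehat L$, and two arrows are equal if there is a pointed simplicial homotopy between them. The operations are described as follows.

- The composite of $f:K\to\widehat L$ and $g:L\to\widehat N$ is $\hat gf$, where $\hat g$ extends $g$ using the chosen fillers.
- An arrow is a pairing of $f$ and $g$ if its projections are equal to them.
- An arrow is a suspension of $f:K\to\widehat L$ if it becomes homotopic to $\Sigma f$ in the Kan replacement of $\Sigma\widehat L$.
- Sums are witnessed by 2-simplices of $\widehat L^K_*$.

Equality and the graphs of all operations are thus $\Sigma^0_1$ relations. By ordinary simplicial homotopy theory, ZFC proves that $\phi^{\mathrm{ar}}$ is equivalent to the classical reading.

**Theorem 17.** *For every sentence $\phi$, HoTT proves $\phi^{\mathrm{syn}}\leftrightarrow\phi^{\mathrm{ar}}$.*

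*Proof.* Send a code $K$ to $|K|$, and an arrow $K\to\widehat L$ to the composite $|K|\to|\widehat L|\simeq|L|$. By Corollary 10, this is a bijection on classes of arrows. By Proposition 16, and because vertices cover a realization, every synthetic object is merely of this form.

Identities, zero arrows and composition are preserved by functoriality. We have natural equivalences $|K\times L|\simeq|K|\times|L|$ and $|\Sigma K|\simeq\Sigma|K|$, and the second also holds with $\widehat L$ in place of $K$. Together with Corollary 10, these show that each relation listed above holds exactly when the corresponding equation holds between the realizations. Iterated operations follow by induction on the number of iterations.

Now use induction on the formula. For a quantifier over objects, note that the synthetic reading is a proposition and is invariant under equivalence. ∎

A *∀∃ sentence* is the universal closure of an implication between formulas built from atomic ones by $\wedge$, $\vee$ and $\exists$.

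**Corollary 18.** *Let $\phi$ be a sentence.*

1. *If $\phi$ is ∀∃ and Peano arithmetic proves $\phi^{\mathrm{ar}}$, then HoTT proves $\phi^{\mathrm{syn}}$.*
2. *If $\phi$ is ∀∃ and ZFC proves its classical reading, then HoTT with propositional resizing proves $\phi^{\mathrm{syn}}$.*
3. *If ZFC proves the classical reading of $\phi$, then HoTT with excluded middle proves $\phi^{\mathrm{syn}}$.*

*Proof.* For a ∀∃ sentence, $\phi^{\mathrm{ar}}$ is the universal closure of an implication between $\Sigma^0_1$ formulas. It is therefore equivalent to a $\Pi^0_2$ sentence in Heyting arithmetic. Peano arithmetic is conservative over Heyting arithmetic for such sentences [12], so Theorem 17 gives (1). Parts (2) and (3) follow from Theorem 17 and Lemma 20 in the appendix. ∎

### 3.3 Examples

In these examples, spheres and homotopy groups are the usual synthetic ones of [29]. The realization does not occur in the statements.

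**Hopf invariant one.** Say that $S^n$ is an H-space if some $\mu\in[S^n\times S^n,S^n]$ satisfies $\mu\circ(\mathrm{id},0)=\mu\circ(0,\mathrm{id})=\mathrm{id}$. For $n=7$ this is a true existential sentence. By Corollary 18(1), HoTT proves that $S^7$ is an H-space, a case left open in [8]. Adams's theorem [1] is ∀∃. So HoTT with resizing proves
$$\forall n.\quad S^n\text{ is an H-space}\ \leftrightarrow\ n\in\{0,1,3,7\}.$$

**Exponents.** The theorem of Cohen, Moore and Neisendorfer [9, 21] is ∀∃. So HoTT with resizing proves that, for all odd primes $p$, all $n,k\ge1$, all $r$ and all $\alpha\in\pi_k(S^{2n+1})$,
$$p^r\alpha=0\ \to\ p^n\alpha=0 .$$

**Nilpotence.** Nishida's theorem [22] is ∀∃. So HoTT with resizing proves that, for all $n$, all $k\ge1$ and all $\alpha\in\pi_{n+k}(S^n)$, there are $m$ and $r$ with
$$\Sigma^r\big(\alpha\circ\Sigma^k\alpha\circ\dots\circ\Sigma^{mk}\alpha\big)=0 .$$

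### 3.4 A variation for infinite complexes

Whitehead's principle is not available in HoTT. Nevertheless, classical weak equivalences between computable complexes become actual equivalences of types.

**Corollary 19.** *Let $f:X\to Y$ be a map of simplicial sets given by primitive recursive data. If ZFC proves that $f$ is a weak homotopy equivalence, then HoTT with resizing proves that $|f|$ is an equivalence.*

*Proof.* By attaching formal horn fillers, factor $f$ as an anodyne extension followed by a Kan fibration $p$. The factorization is again primitive recursive. ZFC proves that every boundary lifting problem for $p$ has a solution. This statement and the simplicial identities for the data are $\Pi^0_2$, so Lemma 20 applies. Choosing least solutions makes $p$ a trivial fibration. Conclude by Lemmas 3 and 5. ∎

## 4 Conclusions and related work

We have shown that univalence and pushouts determine the homotopy theory of finite complexes, provably and uniformly in the dimension. The coherence problem is avoided because the realization is a single pushout of 1-types. Resizing is used only for its proof-theoretic strength: whenever the arithmetical form of a statement is provable without it, so is the synthetic form.

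The proofs obtained by transfer are translations of classical ones, and we do not claim that they are short or feasible to run. The construction also depends on the simplices forming sets, so it does not define semisimplicial types. It remains to decide whether the comparison extends to all closed terms. For instance, does HoTT prove, for each closed term of type $\mathbb N\to\mathbb N$, that it agrees with a specific Turing machine?

**Related work.** That every homotopy type can be recovered from a groupoid by killing a perfect subgroup is due to Kan and Thurston [15]. The embedding of a double into an acyclic amalgam comes from Baumslag, Dyer and Heller [3]. Building a complex and an acyclic cone on it simultaneously follows Maunder [20], and Leary [18] gives a related functorial construction. Sections 2.4 and 2.5 adapt these ideas to a strictly functorial form with contractible simplices. They depend on Wärn's theorem [30] and on the treatment of acyclic types by Buchholtz, de Jong and Rijke [7]. The arguments of Sections 2.1–2.3 follow classical simplicial homotopy theory [13] and its constructive version [14].

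Barton and Campion [2] proved in HoTT that the homotopy groups of spheres are finitely presented. Combined with homotopy canonicity [4], this determines each individual group, but says nothing about statements that quantify over the dimension. Theorem 17 covers such statements.

The models of [10, 11, 26] interpret type theory in spaces built from sets. The present paper goes in the opposite direction, by interpreting such spaces as types.

## A Appendix: arithmetical consequences of set theory

The following lemma combines the standard construction of sets as graphs (see [27] and [29, §10.5]) with Friedman's translation [12]. We claim no novelty for it.

**Lemma 20.** *HoTT with excluded middle proves every arithmetical theorem of ZFC. HoTT with propositional resizing proves every $\Pi^0_2$ theorem of ZFC.*

*Proof.* By Gödel's constructible universe, ZF and ZFC have the same arithmetical theorems.

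**Excluded middle.** Call a type small if it lies in the lowest universe. Let $V$ be the type of small sets equipped with a well-founded extensional relation and a root from which every point can be reached. These structures are rigid, so $V$ is a set by univalence. Write $a\in b$ if $a$ is isomorphic to the part of $b$ below an immediate predecessor of the root.

This relation is extensional and well-founded, and the members of any $b$ are indexed by a small set. Conversely, any family in $V$ indexed by a small set is the family of members of some element: put a new root above its disjoint union, and divide by the largest bisimulation.

Pairing, union and infinity follow. Separation and power set follow because the set of propositions is small. Replacement follows because a functional relation on $V$ is a function, by unique choice. So $V$ is a model of ZF whose natural numbers are $\mathbb N$.

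**Resizing.** Suppose ZF proves $\forall m\,\exists n\,A(m,n)$, with $A$ primitive recursive. Fix $m:\mathbb N$, let $Q$ be the proposition $\exists n\,A(m,n)$, and put $jP=((P\to Q)\to Q)$. This is a Lawvere–Tierney topology. A type $Z$ is a *sheaf* if $Z\to(P\to Z)$ is an equivalence for every proposition $P$ such that $jP$ holds [25]. By resizing, only small $P$ need be considered.

Sheaves are closed under $\Pi$-, $\Sigma$- and identity types. The small sheaves form a univalent universe, and this universe is itself a sheaf: a family $Z$ over such a $P$ is glued to $\prod_{p:P}Z(p)$. The sheaves that are sets form the usual sheaf topos. It is Boolean, its subobject classifier is small, and its natural numbers are the sheafification of $\mathbb N$.

The construction of $V$ uses only this structure, so it can be carried out among sheaves. Therefore $\exists n\,A(m,n)$ holds there. Sheafification preserves primitive recursive functions, so this says that $jQ$ holds. Finally, $jQ$ is $(Q\to Q)\to Q$, which implies $Q$. ∎
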